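\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fix}{\operatorname{Fix}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Compact $G_2$-spaces with conical singularities]{Compact spaces with holonomy $G_2$ and isolated conical singularities}
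\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct compact $7$-dimensional spaces with holonomy $G_2$ and isolated conical singularities. The singularities are modelled on the cone over the nearly K\"ahler $S^3\times S^3$, and the spaces are built from circle bundles with short fibres over real nodal Calabi-Yau $3$-folds. An intersection of a quadric and a quartic in $\P^5$ gives an example with $22$ singular points. As an application, we obtain compact manifolds with holonomy $G_2$ that degenerate by forming conical singularities.
\end{abstract}

\maketitle

\section{Introduction}

In 1989, Bryant and Salamon \cite{BS} found the first complete metrics with holonomy $G_2$, all of which are asymptotic to cones. Compact examples came later, from Joyce's resolutions of flat orbifolds \cite{JoyceBook}, from twisted connected sums \cite{Kovalev,CHNP}, and from the construction of Joyce and Karigiannis \cite{JK}. It has remained open whether a cone with holonomy $G_2$ can occur as a singularity of a \emph{compact} $G_2$-space. The question matters for the boundary of the $G_2$ moduli space, and for M-theory, where such singularities have been studied since 2001 \cite{AcW,AtW}. Karigiannis \cite{Kar} showed how to desingularise these spaces, and Karigiannis and Lotay \cite{KL} developed their deformation theory. However, no example has been found to which these theories apply; see \cite{FHN3} for the state of the problem in 2026.

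Several approaches have been suggested. Let $X$ be a Calabi-Yau $3$-fold with an anti-holomorphic involution $\sigma$. The construction of \cite{JK} resolves the orbifold $(S^1\times X)/\Z_2$ when the real locus of $X$ carries a harmonic $1$-form without zeros, and Chiu, Platt and Spicer \cite{CPS} recently produced such forms. Zeros of the $1$-form are expected to give cones over $\C\P^3$, but the required local model is not known. Chen \cite{Chen} studied twisted connected sums of nodal building blocks, and records a conjecture of Donaldson and Witten that these lead to cones over $S^3\times S^3$. Finally, Foscolo, Haskins and Nordstr\"om \cite{FHN2} found a noncompact $G_2$-space $Z$ with one conical singularity, which at infinity is a circle bundle over the $3$-fold node. They proposed using it to construct compact singular $G_2$-spaces close to a conically singular Calabi-Yau $3$-fold.

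The purpose of this paper is to solve the existence problem by carrying out this last proposal. We replace the product $S^1\times X$ by a nontrivial circle bundle, defined away from the nodes of $X$ and from a collection of special Lagrangian spheres. Our main theorem is as follows; the terminology is explained in Sections~\ref{sec:prelim} and~\ref{sec:setup}.

\begin{thm}\label{thm:main1}
Let $(X,\omega,\Omega)$ be a nodal Calabi-Yau $3$-fold with $2n>0$ nodes such that $X^\reg$ is simply connected and $H^2(X^\reg,\R)=\R[\omega]$. Let $\sigma$ be an anti-holomorphic involution with $\sigma^*\omega=-\omega$, $\sigma^*\Omega=\bar\Omega$ and $\fix(\sigma)\ne\emptyset$. Let $L=\bigsqcup L_j\subset X^\reg$ be a $\sigma$-invariant finite union of disjoint embedded $3$-spheres calibrated by $\Re\Omega$, with $\fix(\sigma)\subset L$. Suppose that there is a class $c\in H^2(X^\reg\setminus L,\Z)$, with degree $m_j$ around $L_j$, such that:
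\begin{enumerate}
\item[(a)] if $L_j\subset\fix(\sigma)$ then $m_j\in\{-2,-4\}$, and otherwise $m_j=1$ and $\sigma(L_j)\neq L_j$;
\item[(b)] $c$ restricts to a generator on the link of every node;
\item[(c)] $c\cdot[\omega]^2=0$.
\end{enumerate}
Then for every sufficiently small $\eps>0$ there is a compact $G_2$-space $M_\eps$ with holonomy equal to $G_2$ and exactly $n$ singular points. Each of these is a conical singularity modelled on the cone over the homogeneous nearly K\"ahler $S^3\times S^3$. As $\eps\to0$, $M_\eps$ converges to $X/\sigma$ in the Gromov-Hausdorff sense.
\end{thm}

\begin{remark}
The spheres are needed because a Killing field on a compact Ricci-flat manifold is parallel, so that one cannot expect a global circle symmetry. We glue in Taub-NUT spaces where $m_j=1$, and the Atiyah-Hitchin space or its double cover where $m_j<0$. This picture comes from the lift of type IIA orientifolds to M-theory \cite{KM}. Its four-dimensional counterpart is Foscolo's construction of collapsing K3 surfaces \cite{Foscolo}.
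\end{remark}

Here is an outline of the proof. Away from $L$ and the nodes we use a circle-invariant $G_2$-structure with fibres of length $2\pi\eps$. As in \cite{FHN1}, it solves the Apostolov-Salamon equations \cite{AS} to first order in $\eps$. We express the first order term through the Green form of the cycle $\sum m_jL_j$, an object considered by Hitchin \cite{Hitchin}. We then glue in the four-dimensional spaces along $L$, and a copy of $Z$ at each conjugate pair of nodes. The resulting closed $G_2$-structure has torsion of size $\eps^{5/3}$ in the $L^2$ norm of the base.

This is far too large for Joyce's existence theorem \cite{JoyceBook}, which loses a factor $\eps^{-3}$ in passing from that norm to $C^0$. The main point of our analysis is that the loss can be reduced to almost $\eps^{-3/2}$. We prove that the Hodge projection onto exact $3$-forms is bounded, uniformly in $\eps$, in a Morrey norm. The proof is an energy comparison, and it needs no Fredholm theory on the noncompact models. At the singular points the projection creates finitely many unbounded terms. These turn out to be Lie derivatives of the $G_2$-structure, so they can be discarded.

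We then find a $3$-fold to which Theorem~\ref{thm:main1} applies.

\begin{thm}\label{thm:main2}
There is a real complete intersection of a quadric and a quartic in $\P^5$, with $44$ nodes, that satisfies the hypotheses of Theorem~\ref{thm:main1}. Hence there exists a compact $7$-dimensional space with holonomy $G_2$ whose singular set consists of $22$ conical singularities with link $S^3\times S^3$. Its smooth part is simply connected and has $(b^2,b^3)=(4,69)$.
\end{thm}

The topological obstruction in \cite{Kar} vanishes for this example, which gives the following.

\begin{cor}\label{cor:main}
There is a compact simply connected $7$-manifold with $(b^2,b^3)=(4,69)$ and a family of metrics with holonomy $G_2$ on it that converges, without collapsing, to a space as in Theorem~\ref{thm:main2}. A Bryant-Salamon space $S^3\times\R^4$ bubbles off at each singular point.
\end{cor}

\begin{remark}
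Our method does not produce the cones over $\C\P^3$ or $SU(3)/T^2$, and the existence of compact examples with those singularities remains open.
\end{remark}

Section~\ref{sec:prelim} collects what we need about the two cones and the local models. Theorem~\ref{thm:main1} is proved in Section~\ref{sec:analysis}. In Section~\ref{sec:spheres} we find special Lagrangian spheres in partial smoothings of nodal $3$-folds. These are used in Section~\ref{sec:example} to prove Theorem~\ref{thm:main2} and Corollary~\ref{cor:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Forms on cones}\label{sec:cones}
Consider a Ricci-flat cone of dimension $d\in\{6,7\}$ without parallel $1$-forms, with radius $r$ and Euler field $E=r\partial_r$. We write $u=O(r^\lambda)$ if $|\nabla^ku|\le C_kr^{\lambda-k}$ for all $k$. A $k$-form $\gamma$ is homogeneous of \emph{rate} $\lambda$ if $\Lie_E\gamma=(\lambda+k)\gamma$. We use three standard facts.

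\begin{enumerate}
\item[(C1)] Homogeneous harmonic functions of rate in $(2-d,0)$ vanish, and so do homogeneous harmonic $1$-forms of rate in $[2-d,0]$. Indeed $\Delta=\nabla^*\nabla$, so $\lambda(\lambda+d-2)$ is an eigenvalue of a connection Laplacian on the link.
\item[(C2)] If $\gamma$ is a closed and coclosed $k$-form of rate $\lambda$, then $\beta=\iota_E\gamma$ satisfies $d\beta=(\lambda+k)\gamma$ and $d^*\beta=0$. In particular $\beta$ is harmonic.
\item[(C3)] Let $\mathcal D$ be $d+d^*$, or the Laplacian on functions or $1$-forms, for a metric equal to the cone metric up to $O(r^\nu)$ as $r\to0$. Let $p$ be its order. Suppose that $u=O(r^\lambda)$ and $\mathcal Du=O(r^{\lambda'-p})$, where $\lambda'\in(\lambda,\lambda+\nu)$ avoids the discrete set of rates of homogeneous solutions on the cone. Then $u$ is a finite sum of such solutions, of rates in $[\lambda,\lambda')$, plus $O(r^{\lambda'})$. The same holds in weighted H\"older spaces, and for $u\in L^2$ one can start from $\lambda=-d/2$. See \cite{LM,KL}.
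\end{enumerate}

\subsection{Nodal Calabi-Yau $3$-folds}
Let $C=\{\sum z_i^2=0\}\subset\C^4$. It is a Calabi-Yau cone $(C,\omega_C,\Omega_C)$, with $r$ a multiple of $|z|^{2/3}$ and $\omega_C=\frac i2\partial\bar\partial r^2=\frac12d(r^2\eta)$. Here $\eta$ is the contact form of the link $T=SU(2)^2/U(1)\cong S^2\times S^3$. The circle bundle $SU(2)^2\to T$ has an invariant connection $\theta_C$. Its curvature $\tau=d\theta_C$ is pulled back from a primitive $(1,1)$-form on $\P^1\times\P^1$, and $[\tau/2\pi]$ generates $H^2(T,\Z)$. A coordinate reflection of $\C^4$ followed by multiplication by $i$ preserves $(\omega_C,\Omega_C)$ and changes the sign of $\tau$.

\begin{definition}
A \emph{nodal Calabi-Yau $3$-fold} $(X,\omega,\Omega)$ is a polarised projective $3$-fold with trivial canonical bundle and only ordinary double points, which admits a smoothing by polarised Calabi-Yau manifolds. Here $\omega$ is the unique Ricci-flat K\"ahler metric with bounded potentials in the polarisation \cite{EGZ}, and $\Omega$ is a holomorphic volume form with $\frac16\omega^3=\frac i8\Omega\wedge\bar\Omega$.
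\end{definition}

\begin{thm}[Theorem 1.4 and Appendix A in \cite{HS}]\label{thm:HS}
A neighbourhood of each node of $X$ is biholomorphic to a neighbourhood of the vertex of $C$ in such a way that $\omega=\omega_C+i\partial\bar\partial w$ with $w=O(r^{2+\nu})$, for some $\nu\in(0,1)$.
\end{thm}

After a rotation of $C$ we also have $\Omega=\Omega_C+O(r^{3/2})$, since the ratio of the two forms is holomorphic.

\begin{lemma}\label{lem:conifold}
Let $\gamma$ be a closed and coclosed form of rate $\lambda$ on $C$.
\begin{enumerate}
\item If $\gamma$ is a $2$-form and $-3\le\lambda<0$, then $\gamma$ is a multiple of $\tau$.
\item If $\gamma$ is a $3$-form and $-3<\lambda\le-1$, then $\gamma=0$.
\end{enumerate}
The eigenvalues of the Laplacian of $T$ on exact $2$-forms and exact $3$-forms are greater than $4$.
\end{lemma}

\begin{proof}
As $\mathrm{Ric}_T=4g_T$, the eigenvalues on coclosed $1$-forms are at least $8$. In (1), $\iota_E\gamma$ restricts to such an eigenform with eigenvalue $(\lambda+2)(\lambda+4)<8$. So $\iota_E\gamma=0$, and $\gamma$ is a harmonic form on $T$.

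In (2), the Laplacian preserves the $SU(3)$-decomposition of forms, so by (C1) $\gamma$ is primitive of type $(2,1)+(1,2)$. The Hodge star acts on these two types by $\pm i$, so we may assume that $\gamma$ has type $(2,1)$. The $(2,0)$-part of $\beta=\iota_E\gamma$ is harmonic of rate $\lambda+1\in(-2,0]$. It is identified with a harmonic $1$-form by $\Omega_C$, and hence vanishes. Thus $\iota_{E^{0,1}}\gamma=0$, and
\[
\Lie_{E^{0,1}}\beta=0,\qquad \Lie_{E^{1,0}}\beta=(\lambda+3)\beta,\qquad E^{1,0}=\tfrac32\textstyle\sum z_i\partial_{z_i}.
\]
If $\beta\neq0$, it is therefore a $(1,1)$-form on $\P^1\times\P^1$ with values in $\mathcal O(k,k)$, where $k=\frac23(\lambda+3)$ must be an integer. So $k=1$. Write $\gamma=\partial\log r^2\wedge\beta+\gamma'$ with $\gamma'$ horizontal. The equation $\omega_C\wedge\gamma=0$ says that $\gamma'=0$ and that $\beta$ is primitive. Since $d\beta=(\lambda+3)\gamma$, the form $\beta$ is closed for the Chern connection. It is also anti-self-dual, hence harmonic. But $H^1(\P^1\times\P^1,\Omega^1(1,1))=H^1(\mathcal O(-1,1)\oplus\mathcal O(1,-1))=0$. This proves (2).

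Finally, a coexact $2$-form $\beta_0$ on $T$ with eigenvalue $a^2$, $a>0$, gives a closed and coclosed form $d(r^a\beta_0)$ of rate $a-3$. So $a>2$.
\end{proof}

\begin{lemma}\label{lem:primitive}
Let $e>0$ be sufficiently small.
\begin{enumerate}
\item On $(SU(2)^2,g_T+e^2\theta_C^2)$, every exact $3$-form $\gamma$ has a primitive of $L^2$ norm at most $\frac12\|\gamma\|_{L^2}$.
\item On the circle bundle over $\{1\le r\le2\}\subset C$, with the metric $g_C+e^2\theta_C^2$, every exact circle-invariant $3$- or $4$-form $\gamma$ has an invariant primitive of $C^k$ norm at most $C_k\|\gamma\|_{C^k}$, with $C_k$ independent of $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma=e\theta_C\wedge b+b'$ be invariant and exact. Integration over the fibres shows that $b=da$ on the base. The form $b'+e\tau\wedge a$ is basic and is exact on the total space. By the Gysin sequence, pullback is injective on $H^3$ and $H^4$, so this form equals $da'$ on the base. Then $\gamma=d(a'-e\theta_C\wedge a)$. This gives (2), and with Lemma~\ref{lem:conifold} it gives (1) for invariant forms. If $\gamma$ is a Fourier mode of weight $k\ne0$, its contraction with the generator of the circle action, divided by $ik$, is a primitive of norm at most $e\|\gamma\|_{L^2}$. Different modes are orthogonal, so (1) follows.
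\end{proof}

\subsection{$G_2$-spaces with conical singularities}
We follow the conventions of \cite[Chapter 10]{JoyceBook}. A positive $3$-form $\varphi$ determines a metric and a $4$-form $\Theta(\varphi)=*\varphi$, and it is torsion-free if both forms are closed. For an $SU(3)$-structure and a complementary covector $e^0$,
\begin{equation}\label{eq:SU3}
\Theta(e^0\wedge\omega+\Re\Omega)=\tfrac12\omega^2-e^0\wedge\Im\Omega .
\end{equation}
In general,
\begin{equation}\label{eq:Theta}
\Theta(\varphi+\gamma)=*\varphi+D\Theta(\gamma)+\mathcal Q(\gamma),\qquad D\Theta(\gamma)=*\big(\tfrac73\pi_1\gamma+2\pi_7\gamma-\gamma\big),
\end{equation}
where $\mathcal Q$ is a smooth $G_2$-equivariant function vanishing to second order at $0$. Let $(K,\varphi_K)$ be the cone over the homogeneous nearly K\"ahler $S^3\times S^3$, with radius $t$. It has holonomy $G_2$.

\begin{definition}
A \emph{compact $G_2$-space with conical singularities modelled on $K$} is a compact connected space $M$ with the following properties. The complement $M^\reg$ of a finite set is a manifold with a torsion-free $G_2$-structure $\varphi$. Each point of the finite set has a neighbourhood identified with a neighbourhood of the vertex of $K$, on which $\varphi=\varphi_K+O(t^\delta)$ for some $\delta>0$.
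\end{definition}

If there is at least one singular point, then $M^\reg$ has holonomy equal to $G_2$. Indeed, finitely many covariant derivatives of the curvature of $K$ span $\mathfrak g_2$ at a point, and this condition is open.

\begin{lemma}\label{lem:G2cone}
Let $\gamma\neq0$ be a closed and coclosed $3$-form on $K$ of rate $\lambda\in(-4,0]$. Then either $\lambda=-3$ and $\gamma$ is a harmonic form on the link, or $\lambda>-1$ and $\gamma=a\varphi_K+\Lie_{\nabla k}\varphi_K$. Here $k$ is a harmonic function of rate $\lambda+2$, and $a$ is a constant which vanishes unless $\lambda=0$.
\end{lemma}

\begin{proof}
For $\lambda\le-3$ this is separation of variables; see \cite[Section 2.2]{Kar}. Let $\lambda>-3$. By (C1), after subtracting $a\varphi_K$ we have $\gamma\in\Lambda^3_{27}$. Put $\beta=\iota_E\gamma$, and define a $1$-form by $u(Y)=\langle\beta,\iota_Y\varphi_K\rangle$. It represents $\pi_7\beta$, so it is harmonic of rate $\lambda+1$. It is coclosed because $d(\beta\wedge*\varphi_K)=(\lambda+3)\gamma\wedge*\varphi_K=0$. If $\lambda\le-1$, then $u=0$ by (C1).

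Suppose that $\lambda>-1$. The function $u(E)$ is harmonic of rate $\lambda+2$. For any such function $k$, the form $\Lie_{\nabla k}\varphi_K$ is closed and lies in $\Lambda^3_{27}$. It is coclosed, since $D\Theta$ maps it to the closed form $\Lie_{\nabla k}{*\varphi_K}$. For this form, $u(E)=2\nabla^2k(E,E)=2(\lambda+2)(\lambda+1)k$. After a subtraction we may therefore assume that $u(E)=0$. Then $u$ restricts to a coclosed eigenform on the link with eigenvalue $(\lambda+2)(\lambda+5)\le10$. The Einstein constant is $5$, so by Bochner's formula either $u=0$, or $\lambda=0$ and $u$ is dual to a Killing field $Y$. In the second case $Y$ preserves $\varphi_K$, so $\iota_Y\varphi_K\wedge*\gamma$ is closed. It is homogeneous and not dilation invariant, so its integral over the link vanishes. This integral is $\pm\int|u|^2$, and again $u=0$.

We now have $\pi_7\beta=0$ and $\iota_E\beta=0$. So $\beta$ restricts to a coclosed primitive $(1,1)$-form on the link, with eigenvalue $(\lambda+3)(\lambda+4)\in(0,12]$. There are no nonzero such forms on $S^3\times S^3$, by \cite{MS} and \cite[Section 6]{KL}. Hence $\beta=0$, and what remains of $\gamma$ is zero.
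\end{proof}

The next lemma is due to Joyce \cite[Section 10.3]{JoyceBook}. We repeat his argument to check that it allows conical ends.

\begin{lemma}\label{lem:bianchi}
Let $\varphi$ be a closed $G_2$-structure on a manifold that is compact apart from finitely many conical ends $t\to0$. Let $\tilde\varphi$ and $\chi$ be closed $C^1$ forms with $|\tilde\varphi-\varphi|+|\chi-*\varphi|\le\eps_1$, a small universal constant. Suppose that
\[
d\Theta(\tilde\varphi)=df\wedge\chi+dv\wedge\varphi
\]
for a $C^1$ function $f$ and a $C^1$ $1$-form $v$ with $|f|+|v|+t|df|+t|dv|\le Ct^{-1}$ on the ends. Then $\tilde\varphi$ is torsion-free.
\end{lemma}

\begin{proof}
The boundary terms in Stokes' theorem are of size $t^3$, so $\int dv\wedge dv\wedge\varphi=0$ and $\int df\wedge dv\wedge\chi=0$. The first identity gives $\|dv\|^2=3\|\pi_7dv\|^2$ in $L^2$. The second shows that the $L^2$ product of $df\wedge*\varphi$ with $\pi_7dv\wedge\varphi$ is bounded by $C\eps_1\|df\|\|dv\|$. Since $\tilde\varphi$ is closed, $d\Theta(\tilde\varphi)$ has no $\Lambda^5_7$-component with respect to $\tilde\varphi$. Hence
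\[
\|df\wedge*\varphi+\pi_7dv\wedge\varphi\|\le C\eps_1(\|df\|+\|dv\|).
\]
Together these force $df=0$ and $dv=0$.
\end{proof}

\subsection{The local models}\label{sec:models}
Let $x\in\R^3$ and $\rho=|x|$. From now on $(i,j,k)$ runs over the cyclic permutations of $(1,2,3)$ when these are used as coordinate indices. Let $P_m\to\R^3\setminus\{0\}$ be the circle bundle of degree $m$, with a connection $\theta_m$ of curvature $F_m=\frac m2\mathrm{vol}_{S^2}$. The Gibbons-Hawking triple is
\begin{align*}
\hat\omega_i&=\eps\theta_m\wedge dx^i+\Big(1+\frac{\eps m}{2\rho}\Big)dx^{jk}=d\hat\lambda_i,\\
\hat\lambda_i&=-\eps x^i\theta_m+\frac12\Big(1+\frac{\eps m}{\rho}\Big)(x^jdx^k-x^kdx^j).
\end{align*}
For $m=1$ it completes to the Taub-NUT space $N_1\cong\R^4$. For even $m$ there is an involution of $P_m$ that covers $x\mapsto-x$ and sends $\theta_m$ to $-\theta_m$. Let $N_{-4}$ be the Atiyah-Hitchin space, and let $N_{-2}$ be its double cover, which is homotopy equivalent to $S^2$. For $m=-2,-4$, the end of $N_m$ is the quotient of the end of $P_m$ by this involution. At the appropriate scale, the hyperk\"ahler triple $\omega_i$ of $N_m$ differs from $\hat\omega_i$ by the differential of a form that is exponentially small in $\rho/\eps$, with all derivatives \cite{AH,Foscolo,SS}.

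On each $N_m$ the forms $\omega_i$ are rotated by a connected group of isometries, so they are exact. As the ends have $b^1=0$, we can write $\omega_i=d\lambda_i$ with $\lambda_i-\hat\lambda_i$ exponentially small. We make this choice for $\eps=1$ and rescale. We extend $\rho$ to a function of size at most $C\eps$ on the compact part of $N_m$.

\begin{prop}[Foscolo-Haskins-Nordstr\"om]\label{prop:Z}
There is a circle-invariant, exact, torsion-free $G_2$-structure $\varphi_Z$ on $Z=(0,\infty)\times SU(2)^2$ such that, for suitable radial coordinates $t$ and $r$,
\begin{align*}
\varphi_Z&=\varphi_K+O(t^2)&&\text{as }t\to0,\\
\varphi_Z&=\theta_C\wedge\omega_C+\Re\Omega_C-\tfrac12r^2\eta\wedge\tau+O(r^{-2})&&\text{as }r\to\infty.
\end{align*}
\end{prop}

\begin{proof}
This is the space of \cite[Theorem A]{FHN2}, and we only have to read off the rates. In terms of left-invariant coframes $\mathsf e_i,\mathsf e_i'$ on the two factors,
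\[
\varphi_Z=d\big(a(\mathsf e_1\wedge\mathsf e_1'+\mathsf e_2\wedge\mathsf e_2')+b\,\mathsf e_3\wedge\mathsf e_3'\big).
\]
The cone is given by $b=a\propto t^3$. The stated model at infinity equals $\Re\Omega_C-\frac12d(r^2\theta_C\wedge\eta)$, and is given by $a\propto r^3$, $b\propto r^2$; this fixes the phase of $\Omega_C$ and the sign of $\theta_C$. Regard $b$ as a function of $a$. The torsion-free equation is $2Wb''=b'(W_a-2b'W_b)$, where $W=4a^2b^2-b^4$. With $x=b/a$, $y=ab'/b$ and time $\log a$, it becomes
\[
\dot x=x(y-1),\qquad \dot y=y\,\frac{8-x^2-y(12-5x^2)}{4-x^2}.
\]
The solution leaves the saddle $(1,1)$, whose unstable eigenvalue is $(\sqrt{145}-7)/6>2/3$. This gives the first estimate. It then stays in the forward invariant region $\{0<x<1,\ 2/3<y<1\}$ and tends to $(0,2/3)$, where the eigenvalues are $-1/3$ and $-2$. Since $\dot y$ depends on $x$ only through $x^2$, we get $y=2/3+O(a^{-2/3})$ and $b=b_0a^{2/3}(1+O(a^{-2/3}))$. Scaling fixes the constant $b_0$, and the second estimate follows.
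\end{proof}

\section{Compact $G_2$-spaces with conical singularities}\label{sec:analysis}

This section contains the proof of Theorem~\ref{thm:main1}, whose hypotheses we assume throughout. Constants are independent of $\eps$, and $\delta>0$ is a small fixed number.

\subsection{Setup}\label{sec:setup}
Put $X^\circ=X^\reg\setminus L$. Each end of $X^\circ$ has cross-section $S^2\times S^3$, and $\omega$ is exact there. So $[\omega]$ has a unique lift to $H^2_c(X^\circ,\R)$, which gives the meaning of hypothesis (c).

On $L_j$ choose an oriented orthonormal coframe $e^1,e^2,e^3$. The complex structure and the exponential map then identify a tubular neighbourhood with a subset of $L_j\times\R^3$. At the points of $L_j$,
\begin{equation}\label{eq:flat}
\begin{gathered}
\omega=\sum e^i\wedge dx^i,\qquad \Re\Omega=e^{123}-\sum e^i\wedge dx^{jk},\\
\Im\Omega=\sum e^{jk}\wedge dx^i-dx^{123}.
\end{gathered}
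\end{equation}
The \emph{degree} of a class around $L_j$ is its value on a small sphere about $0\in\R^3$. We write $m=m_j$ when working near $L_j$. If $L_j\subset\fix(\sigma)$, then $\sigma$ acts by $x\mapsto-x$. The other spheres, and the nodes, come in conjugate pairs. We make all choices at one member of a pair and transport them by $\sigma$.

Let $\A^s$ be the space of forms on the punctured tube that are bounded by $C\rho^s$, together with all their iterated derivatives along smooth vector fields tangent to $L_j$. A distribution conormal to $L_j$ with symbol of order $-3$ in the normal directions lies in $\A^{-1/2}$ \cite[Section 18.2]{Hormander}.

Let $\mathsf d_s$ denote the dilation $x\mapsto sx$ and put $I(b)=\int_0^1\mathsf d_s^*(\iota_{\rho\partial_\rho}b)\,ds/s$. For a closed form $b\in\A^{-1/2}$ we have $I(b)\in\A^{1/2}$ and
\begin{equation}\label{eq:poincare}
b=b|_L+dI(b),\qquad b|_L:=\lim_{s\to0}\mathsf d_s^*b.
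\end{equation}
The limit exists because the integral converges with derivatives. It is closed and contains no $dx^i$, so it is pulled back from $L_j$. If $b$ is smooth and vanishes at the points of $L_j$, then $b|_L=0$ and $I(b)$ is smooth and vanishes to second order.

\subsection{The ansatz closed $G_2$-structure}
Let $D$ be the distance in $X$ to the union of $L$ and the nodes. The two gluing radii are
\[
\rho_0=\eps^{2/3},\qquad r_0=\eps^{2/(2+\delta)}.
\]
Let $Z_\eps$ be $Z$ with the form $\eps^3\varphi_Z$, and with $r$ and $t$ multiplied by $\eps$. Lemma~\ref{lem:first} below provides a circle bundle $P\to X^\circ$, with a connection $\theta$ and a free involution $\tilde\sigma$. We form a compact space $M$ from three kinds of pieces:
\begin{itemize}
\item the part of $P/\tilde\sigma$ where $\rho\ge\rho_0$ and $r\ge r_0$;
\item the part of $L_j\times N_{m_j}$ where $\rho\le2\rho_0$, for each $\sigma$-orbit of spheres;
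\item the part of $Z_\eps$ where $r\le2r_0$, with its vertex added, for each pair of nodes.
\end{itemize}

\begin{prop}\label{prop:error}
For small $\eps$ there are a closed $G_2$-structure $\varphi$ and a closed $4$-form $\chi$ on $M^\reg$ with the following properties. Put $\psi=\varphi-*\chi$.
\begin{enumerate}
\item Where $r\le r_0$ we have $\varphi=\eps^3\varphi_Z$ and $\psi=0$. Where $\rho\le\rho_0$ we have $|\psi|\le C\rho_0$. Elsewhere $|\psi|\le C\eps^2D^{-2}$. The same bounds hold for $\eps^k|\nabla^k\psi|$.
\item The metric $g$ of $\varphi$ differs from $g_X+\eps^2\theta^2$ by at most $C\eps/D+o(1)$ where $D\ge C\eps$. Near $L_j$ it differs from the product metric of $L_j\times N_{m_j}$ by at most $C\rho+o(1)$. Outside the sets $\{t<\eps/2\}$, the structure $\eps^{-3}\varphi$ has uniformly bounded geometry.
\end{enumerate}
\end{prop}

We first solve the equations to first order in $\eps$. Near $L_j$ put
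\[
H_m=\frac m{2\rho}\,dx^{123},\qquad \kappa_m=\tfrac12\iota_{\rho\partial_\rho}H_m .
\]
Then $d\kappa_m=H_m$ and $F_m\wedge\kappa_m=0$, and $F_m=d^*H_m$ on $\R^3$.

\begin{lemma}\label{lem:first}
There is a circle bundle $P\to X^\circ$ with a connection $\theta$ of curvature $F$, and an involution $\tilde\sigma$ of $P$ covering $\sigma$ with $\tilde\sigma^*\theta=-\theta$. On $X^\circ$ there are a function $h$, $3$-forms $H,\Upsilon$ and a $4$-form $\zeta$, with $H$ odd and the others even under $\sigma$, such that:
\begin{enumerate}
\item $d\Upsilon=-F\wedge\omega$, \ $\frac12dh\wedge\omega^2=F\wedge\Im\Omega$, \ $dH=0$ \ and \ $d\zeta=F\wedge H$.
\item At $e^0\wedge\omega+\Re\Omega$ we have $D\Theta(\Upsilon)=\frac12h\omega^2+e^0\wedge H$.
\item Near a node, $P$ is identified with the bundle pulled back from $SU(2)^2\to T$. The forms $\theta-\theta_C$ and $\Upsilon+\frac12r^2\eta\wedge\tau$ are $O(r^{\delta-1})$. Moreover $h,H=O(r^{-1})$ and $\zeta=O(r^{-2})$.
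\item Near $L_j$, $P$ is identified with $L_j\times P_m$, compatibly with the involutions if $m<0$. The forms
\[
\theta-\theta_m,\qquad h-\frac m{2\rho},\qquad \Upsilon+\frac m{2\rho}\sum e^i\wedge dx^{jk}
\]
lie in $\A^{-1/2}$. Moreover $H=d\kappa$ and $\zeta=F\wedge\kappa$, where $\kappa-\kappa_m\in\A^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The Green form.} Let $\delta_L$ be the closed current equal to $m_j\delta(x)\,dx^{123}$ near $L_j$. It is odd under $\sigma$. The $L^2$ de Rham complex of $X^\reg$ has finite-dimensional cohomology \cite{Cheeger}, so it has a Green operator $G$ commuting with $d$. By means of a local parametrix, $G$ extends to currents with compact support in $X^\reg$.

A closed $3$-form $b\in L^2$ has zero class on the link of each node, since otherwise $\int|b|^2$ would diverge like $\int dr/r$. Applying Stokes' theorem to $c\cup[b]$ on $X^\circ$ therefore gives
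\begin{equation}\label{eq:period}
\sum_jm_j\int_{L_j}b=0 .
\end{equation}
So $\delta_L$ is orthogonal to the harmonic forms. Put $H_0=2\pi G\delta_L$ and $F=d^*H_0$. Then $H_0$ is exact and $dF=\Delta H_0=2\pi\delta_L$. Both $H_0$ and $F$ are odd under $\sigma$, and both are square integrable near the nodes.

On $C$ we have $*(r\,dr\wedge\tau)=-r^2\eta\wedge\tau$ and $d^*(r\,dr\wedge\tau)=-2\tau$. Apply (C3) and Lemma~\ref{lem:conifold} near a node, first to $F$ and then to $H_0$. We obtain, for some $n_0\in\R$,
\begin{equation}\label{eq:node}
F=n_0\tau+O(r^{\delta-2}),\qquad H_0=-\tfrac12n_0\,r\,dr\wedge\tau+O(r^{\delta-1}).
\end{equation}

\emph{The equations.} By \eqref{eq:flat}, $\delta_L\wedge\omega=0$ and $\langle\delta_L,\Re\Omega\rangle=0$. So the $1$-form $*(H_0\wedge\omega)$ and the function $\langle H_0,\Re\Omega\rangle$ are harmonic on all of $X^\reg$. By (C1) and (C3) the $1$-form tends to zero at the nodes. Its squared norm is subharmonic, so it vanishes. The function is a constant plus $O(r^\delta)$ at each node, so it is constant by integration by parts. It is zero because $H_0$ is exact. Therefore
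\[
H_0=-\tfrac14h\Im\Omega+A+\bar A,\qquad *H_0=\tfrac14h\Re\Omega+iA-i\bar A,
\]
for a function $h$ and a primitive $(2,1)$-form $A$. Define $\Upsilon_0=h\Re\Omega-*H_0$.

The $(3,1)$-part of $dH_0=0$ reads $\partial A=-\frac i8\bar\partial h\wedge\Omega$. So the $(3,1)$-part of $*F=-d{*H_0}$ is $-\frac14\bar\partial h\wedge\Omega$. Also $\omega\wedge*F=-d(\omega\wedge*H_0)=0$, so $F$ is primitive. For a primitive $2$-form, $*F+F\wedge\omega$ is twice the part of $*F$ of type $(3,1)+(1,3)$. Hence
\[
*F+F\wedge\omega=-dh\wedge\Re\Omega .
\]
This says that $d\Upsilon_0=-F\wedge\omega$. It also expresses $F^{2,0}$ in terms of $dh$, and the same linear relation can be written as $F\wedge\Im\Omega=\frac12dh\wedge\omega^2$. (By $SU(3)$-equivariance it is enough to check this in \eqref{eq:flat} with $dh=dx^1$ and $F=-dx^{23}$.) Finally, \eqref{eq:Theta} gives
\[
D\Theta(\tfrac34\Re\Omega)=\tfrac12\omega^2-\tfrac14e^0\wedge\Im\Omega,\qquad D\Theta(-iA+i\bar A)=e^0\wedge(A+\bar A).
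\]
So (2) holds for $(h,H_0,\Upsilon_0)$.

\emph{The bundle.} The class $[F]-2\pi c$ has degree zero around each $L_j$. It therefore extends to $X^\reg$, and equals $a_0[\omega]$ for some $a_0\in\R$. On the ends of $X^\circ$, $\omega$ has primitives of size $D$, while $|F|\le CD^{-2}$. So Stokes' theorem gives $[F]\cdot[\omega]^2=\int F\wedge\omega^2=0$. By (c), $a_0=0$. Thus $F$ is the curvature of a connection $\theta$ on a circle bundle $P$ with class $c$. By (b), $n_0=\pm1$, and we choose the chart at the node so that $n_0=1$.

Radial integration from the vertex gives a primitive of $F-\tau$ that is $O(r^{\delta-1})$. The punctured neighbourhood is simply connected, so this yields the identification in (3). The estimates there for $h,H_0,\Upsilon_0$ follow from \eqref{eq:node}.

Near $L_j$, $H_0$ is conormal with the same principal symbol as $H_m$, so $H_0-H_m\in\A^{-1/2}$. This gives the estimates for $h$ and $\Upsilon_0$ in (4). The current $F-F_m$ is closed across $L_j$ and has symbol of order $-2$. Applying a parametrix for $d$ and using $H^2(L_j)=0$, we get a primitive $a\in\A^{-1/2}$. If $m<0$ we take $a$ to be odd under $\sigma$. Then $(P,\theta-a)$ is isomorphic to $(L_j\times P_m,\theta_m)$.

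Since $X^\circ$ is simply connected and $\sigma^*F=-F$, there is a lift $\tilde\sigma$ that reverses the circle action and sends $\theta$ to $-\theta$. Its square is a constant rotation. Near a component of $\fix(\sigma)$ it sends $\theta_m$ to $-\theta_m$, so it is conjugate by a constant rotation to the involution of $P_m$. Hence $\tilde\sigma^2=1$, and the identifications in (4) can be made equivariant.

\emph{The phase of the spheres.} The form $H_0-H_m$ is exact on the punctured tube, so $(H_0-H_m)|_L$ has integral zero on $L_j$. If $V$ is the Hamiltonian vector field of a function $u$, then $\Lie_V\Im\Omega$ restricts to $\pm\Delta(u|_{L_j})\,e^{123}$ on $L_j$ \cite{McLean}. So we can choose a $\sigma$-invariant Hamiltonian field $V$, supported near $L$, such that
\[
H=H_0-\Lie_V\Im\Omega,\qquad \Upsilon=\Upsilon_0+\Lie_V\Re\Omega
\]
satisfy $(H-H_m)|_L=0$. The added terms are smooth and exact. They preserve (2), as one sees by differentiating \eqref{eq:SU3} along the flow of $V$. We set $\kappa=\kappa_m+I(H-H_m)$.

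\emph{The form $\zeta$.} The form $F\wedge H$ is exact on $X^\circ$ because $H$ is. Near $L_j$ it has the primitive $F\wedge\kappa$. Near a node it is $O(r^{-3})$, and radial integration gives a primitive that is $O(r^{-2})$. Since $H^4(S^2\times S^3)=0$, some global primitive $\zeta$ agrees with these near the ends. We average it under $\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:error}]
On $P$ define
\begin{align*}
\varphi_\out&=\eps\theta\wedge\omega+\Re\Omega+\eps\Upsilon,\\
\chi_\out&=-\eps\theta\wedge\Im\Omega+\tfrac12(1+\eps h)\omega^2+\eps^2(\theta\wedge H-\zeta).
\end{align*}
By Lemma~\ref{lem:first} these forms are closed and $\tilde\sigma$-invariant. Where $D\ge C\eps$, they satisfy
\begin{equation}\label{eq:outer}
|\Theta(\varphi_\out)-\chi_\out|\le C\eps^2D^{-2}.
\end{equation}
Here and in the rest of the proof, each derivative costs at most a factor $C/(D+\eps)$.

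\emph{Gluing at a node.} On $r_0\le r\le2r_0$ we have $r^\delta\sim\eps^2r^{-2}$. By Proposition~\ref{prop:Z}, Lemma~\ref{lem:first}(3) and \eqref{eq:outer}, the closed invariant forms $\varphi_\out-\eps^3\varphi_Z$ and $\chi_\out-\Theta(\eps^3\varphi_Z)$ have size $\eps^2r_0^{-2}$ there. The first is exact because the periods of $\varphi_\out$ tend to zero with $r$. The second is exact because $H^4(S^3\times S^3)=0$. Lemma~\ref{lem:primitive}(2), with $e=\eps/r_0$, gives primitives of size $\eps^2r_0^{-1}$. Cutting them off, we interpolate between the two pairs of closed forms with error $C\eps^2r_0^{-2}$.

\emph{Gluing along a sphere.} On $L_j\times N_m$ consider the closed forms
\[
\varphi_\inn=e^{123}+d\sum e^i\wedge\lambda_i,\qquad \chi_\inn=\tfrac12\omega_1^2-d\sum e^{jk}\wedge\lambda_i .
\]
They differ by at most $C(\rho+\eps)$ from the $G_2$-structure $e^{123}-\sum e^i\wedge\omega_i$ and its $4$-form, whose metric is the product. Define $\hat\varphi,\hat\chi$ by the same formulae using $\hat\lambda_i$ and $\hat\omega_1$. For $\rho\ge\rho_0$ the differences $\varphi_\inn-\hat\varphi$ and $\chi_\inn-\hat\chi$ have exponentially small primitives. We claim that
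\begin{equation}\label{eq:match}
\varphi_\out-\hat\varphi=\eps w_L+d\beta_2,\qquad \chi_\out-\hat\chi=d\beta_3,\qquad |\beta_2|+|\beta_3|\le C(\rho^2+\eps\rho^{1/2}),
\end{equation}
where $w_L$ is a fixed $3$-form on $L_j$.

The only term of order $\eps^2$ in $\hat\varphi$ or $\hat\chi$ is the term $\eps^2\theta_m\wedge H_m=-\eps^2d(\theta_m\wedge\kappa_m)$ in $\hat\chi$. The corresponding term in $\chi_\out$ is $-\eps^2d(\theta\wedge\kappa)$. Their difference has the primitive
\[
-\eps^2\big(\theta\wedge(\kappa-\kappa_m)+(\theta-\theta_m)\wedge\kappa_m\big),
\]
which has size $\eps\rho^{1/2}$ because $|\theta|\sim\eps^{-1}$. By \eqref{eq:flat} and Lemma~\ref{lem:first}(4), the rest of either difference in \eqref{eq:match} has the form
\[
\eps\theta\wedge b+b_0+\eps b_1=d\big(I(b_0)-\eps\theta\wedge I(b)\big)+\eps\big(b_1+F\wedge I(b)\big).
\]
Here $b$ and $b_0$ are smooth, closed and zero at the points of $L_j$, and $b_1\in\A^{-1/2}$. The last bracket is closed and lies in $\A^{-1/2}$, so \eqref{eq:poincare} applies to it. Its restriction to $L_j$ is $w_L$ in degree $3$, and is zero in degree $4$. This proves \eqref{eq:match}.

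We now add $\eps w_L$ to $\varphi_\inn$ and cut off the primitives on $\rho_0\le\rho\le2\rho_0$. The error there is at most
\[
C\big(\rho_0+\eps\rho_0^{-1/2}+\eps^2\rho_0^{-2}\big)\le C\rho_0 .
\]
All of these operations commute with $\tilde\sigma$. This proves (1), and (2) can be read off from the construction.
\end{proof}

\subsection{The linear estimate}
Fix $\mu=14/5$ and $\alpha\in(0,1)$. For a $3$-form $\xi$ on $M^\reg$ define the Morrey norm
\[
[\xi]^2=\sup_{p\in M,\ s\ge\eps}\ \Big(\frac\eps s\Big)^\mu\eps^{-7}\int_{B(p,s)}|\xi|^2 .
\]
Let $\mathcal B$ be the space of $3$-forms for which the following norm is finite, for some constants $a_o$ attached to the singular points $o$:
\[
\|\xi\|=[\xi]+\|\xi\|_{C^{1,\alpha}(M\setminus\{t<\eps\})}+\sum_o\Big(|a_o|+\|\xi-a_o\varphi\|_{C^{1,\alpha}_\delta(\{t\le2\eps\})}\Big).
\]
Pointwise norms are those of $g$. Derivatives, H\"older quotients and the weight $t$ are measured in units of $\eps$, so that the last norm controls $(t/\eps)^{-\delta}|\xi-a_o\varphi|$.

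\begin{lemma}\label{lem:small}
$\|\psi\|\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
The H\"older norm is at most $C(\rho_0+\eps^2r_0^{-2})$. Near $L$, the integral of $|\psi|^2$ over a fibre $N_m$ is at most $C\eps\rho_0^5$. So this region contributes at most
\[
C(\eps/s)^\mu\eps^{-6}s^3\rho_0^5\le C\eps^{\mu-8/3}
\]
to $[\psi]^2$. On the rest of $M$, the integral over a ball of radius $s$ is at most $C\eps^5\min(s^2,s^6r_0^{-4})$. This contributes at most $C(\eps/r_0)^{\mu-2}$. Both terms tend to zero because $\mu>8/3$.
\end{proof}

Let $\Pi$ be the $L^2$-orthogonal projection onto the closure of $d\Omega^2_c(M^\reg)$. Then $\Pi\xi$ is exact and $d^*\Pi\xi=d^*\xi$. The following is our main analytic result.

\begin{prop}\label{prop:linear}
For small $\eps$ there is a linear map $\Pi':\mathcal B\to\mathcal B$, bounded independently of $\eps$, such that
\[
\Pi\xi=\Pi'\xi+\Lie_V\varphi .
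\]
Here $V$ is a smooth vector field on $M^\reg$ depending on $\xi$. It is supported in the sets $\{t\le\eps\}$, and satisfies $\Lie_V\varphi=O(t^{-1})$ and $d^*\Lie_V\varphi=O(t^0)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
We use Joyce's form of the equation, with $\Pi'$ in place of $\Pi$. For a $3$-form $\gamma$ define $f(\gamma)$ by $f(\gamma)\varphi=\frac73\pi_1\gamma$, and consider
\begin{equation}\label{eq:fixed}
\xi=\psi+f(\gamma)\psi+*\mathcal Q(\gamma),\qquad \gamma=\Pi'\xi .
\end{equation}
The norm of $\mathcal B$ controls the $C^0$ norm, and $*\mathcal Q$ takes constant multiples of $\varphi$ to constant multiples of $\varphi$. So on a small ball in $\mathcal B$ we have
\[
\|{*\mathcal Q}(\gamma)-{*\mathcal Q}(\gamma')\|\le C(\|\gamma\|+\|\gamma'\|)\|\gamma-\gamma'\|,\qquad \|f(\gamma)\psi\|\le C\|\gamma\|\|\psi\|.
\]
By Lemma~\ref{lem:small}, Proposition~\ref{prop:linear} and the contraction mapping theorem, \eqref{eq:fixed} has a solution with $\|\gamma\|\le C\|\psi\|$. Then $\tilde\varphi=\varphi+\gamma$ is a closed $G_2$-structure.

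Put $\gamma_0=\Pi\xi=\gamma+\Lie_V\varphi$. Since $\varphi$ is torsion-free on the support of $V$, the form $D\Theta(\Lie_V\varphi)=\Lie_V\Theta(\varphi)$ is closed. By \eqref{eq:Theta} we can write
\[
D\Theta(\gamma_0)=-*\gamma_0+f\,(\chi+*\psi)+v\wedge\varphi,
\]
where $f=f(\gamma_0)$ and $v$ is a $1$-form. On the support of $\psi$ we have $f=f(\gamma)$. Using $d{*\gamma_0}=d{*\xi}$ and \eqref{eq:fixed}, we find
\[
d\Theta(\tilde\varphi)=d\big({*\psi}+D\Theta(\gamma_0)+\mathcal Q(\gamma)\big)=df\wedge\chi+dv\wedge\varphi .
\]
So $\tilde\varphi$ is torsion-free by Lemma~\ref{lem:bianchi}.

The form $\gamma$ solves the system
\[
d\gamma=0,\qquad d^*\big(\gamma-f(\gamma)\psi-*\mathcal Q(\gamma)\big)=d^*\psi-d^*\Lie_V\varphi .
\]
Its symbol is injective because $\gamma$ and $\psi$ are small, so $\gamma$ is smooth. Schauder estimates on dyadic annuli give $\tilde\varphi=(1+a_o)\varphi_K+O(t^\delta)$, with all derivatives, near each singular point $o$. Rescaling $t$ removes the factor $1+a_o$. Thus $M_\eps=(M,\tilde\varphi)$ has $n$ conical singularities modelled on $K$, and hence has holonomy $G_2$. The convergence to $X/\sigma$ follows from Proposition~\ref{prop:error}(2).
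\end{proof}

It remains to prove Proposition~\ref{prop:linear}. We estimate the Morrey norm by comparison with harmonic forms, as in the Morrey-Campanato theory of elliptic systems \cite{Giaquinta}. Let $\operatorname{dist}(p)$ be the distance from $p$ to the singular set of $M$.

\begin{lemma}\label{lem:decay}
There are constants $q\in(0,1)$ and $R_0,s_0,c_0,C>0$ such that, for small $\eps$ and all $\xi\in L^2$, the form $\gamma=\Pi\xi$ satisfies
\begin{equation}\label{eq:decay}
\int_{B_{qs}}|\gamma|^2\le\frac12q^\mu\int_{B_s}|\gamma|^2+C\int_{B_s}|\xi|^2
\end{equation}
in each of the following cases:
\begin{enumerate}
\item $B_s=B(p,s)$ and $\eps\le s\le c_0\operatorname{dist}(p)$;
\item $B_s=\{r<s\}$ is centred at a singular point, $R_0\eps\le qs$ and $s\le s_0$.
\end{enumerate}
\end{lemma}

We also need a local statement on the fixed space $Z$.

\begin{lemma}\label{lem:vertex}
There is a finite-dimensional space $\mathcal V$ of vector fields on $Z$, supported in $\{t\le1\}$ and satisfying $\Lie_V\varphi_Z=O(t^{-1})$ and $d^*\Lie_V\varphi_Z=O(t^0)$, with the following property. Let $\gamma\in L^2$ be an exact $3$-form on $\{t<3\}$ with $d^*\gamma=d^*\xi$, where $\xi\in\R\varphi_Z\oplus C^{1,\alpha}_\delta$. Then there is a unique $V\in\mathcal V$ such that $\gamma-\Lie_V\varphi_Z\in\R\varphi_Z\oplus C^{1,\alpha}_\delta$ on $\{t\le2\}$. The norms of this form and of $V$ are at most $C(\|\gamma\|_{L^2}+\|\xi\|)$.
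\end{lemma}

\begin{proof}
Let $\mathcal V$ be spanned by the fields $\nabla k$, multiplied by a fixed cutoff function, where $k$ is harmonic on $K$ of rate in $(1,2]$. Since $\varphi_Z=\varphi_K+O(t^2)$, near the vertex $\Lie_V\varphi_Z$ differs by $O(t)$ from the closed and coclosed form $\Lie_{\nabla k}\varphi_K$. This gives the stated bounds.

We have $(d+d^*)\gamma\in C^{0,\alpha}_{\delta-1}$. Take $\delta$ so small that $d+d^*$ has no homogeneous solutions of rate in $(0,\delta]$, and apply (C3) repeatedly, starting from rate $-7/2$. The homogeneous terms that appear are $3$-forms, so they are given by Lemma~\ref{lem:G2cone}. A term of rate $-3$ would have a nonzero period, while the remainder has none. So it does not occur. Each other term is removed by subtracting $\Lie_V\varphi_Z$ or a multiple of $\varphi_Z$, which keeps $(d+d^*)\gamma$ in $C^{0,\alpha}_{\delta-1}$. This proves existence. Uniqueness holds because $k\mapsto\Lie_{\nabla k}\varphi_K\in\Lambda^3_{27}$ is injective. The estimate follows from the closed graph theorem.
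\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
(1) We first consider a closed and coclosed form $\gamma'$ on a product $U_s=B_{\R^3}(s)\times B_N(s)$ of balls, where $N$ is any complete Riemannian manifold. The Laplacian of $N$ is nonnegative, so compactly supported forms on $U_s$ satisfy
\[
\|\nabla_{\R^3}u\|_{L^2}\le\|(d+d^*)u\|_{L^2}.
\]
Apply this to cutoffs of $\gamma'$ and of its derivatives along $\R^3$, which are again closed and coclosed. We get $s^k\|\nabla_{\R^3}^k\gamma'\|_{L^2(U_{s/2})}\le C\|\gamma'\|_{L^2(U_s)}$ for $k=1,2$. The embedding $H^2\subset L^\infty$ for Hilbert space valued functions on a ball in $\R^3$ now gives
\begin{equation}\label{eq:product}
\int_{U_{qs}}|\gamma'|^2\le Cq^3\int_{U_s}|\gamma'|^2\qquad(0<q<1),
\end{equation}
with a universal constant.

Let $\delta_0>0$. We claim that if $c_0$ and $\eps$ are small enough, then on $B(p,s)$ the metric $g$ is within $\delta_0$, in $C^0$, of a product metric $g'$ on $\R^3\times N$. This follows from Proposition~\ref{prop:error}(2). Within a small fixed distance of $L_j$ we take $N=N_{m_j}$. Elsewhere $\eps\le s\ll D$ and $|F|\le CD^{-2}$, and we take $N$ to be the flat $\R^3\times S^1$ with circle of length $2\pi\eps$.

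On $U_{s/2}\subset B(p,s)$, let $\gamma''$ be the $g'$-orthogonal projection of $\gamma$ onto the closure of $d\Omega^2_c(U_{s/2})$. Then $\gamma'=\gamma-\gamma''$ is closed and $g'$-coclosed. As $\gamma-\xi$ is $g$-orthogonal to $\gamma''$,
\[
\|\gamma''\|_{L^2}\le C\|\xi\|_{L^2(B_s)}+C\delta_0\|\gamma\|_{L^2(B_s)} .
\]
Combining this with \eqref{eq:product}, we get for small $q$
\[
\int_{B_{qs}}|\gamma|^2\le C(q^3+\delta_0^2)\int_{B_s}|\gamma|^2+C\int_{B_s}|\xi|^2,
\]
with $C$ universal. Since $\mu<3$, we obtain \eqref{eq:decay} by choosing first $q$, then $\delta_0$, then $c_0$.

(2) Let $\gamma''$ be the $g$-orthogonal projection of $\gamma$ onto the closure of $d\Omega^2_c(B_s^\reg)$. It is also the projection of $\xi$, so $\|\gamma''\|_{L^2}\le\|\xi\|_{L^2(B_s)}$. The form $\gamma'=\gamma-\gamma''$ is exact and coclosed. By Lemma~\ref{lem:vertex} it is $O(t^{-1})$ at the vertex, so it has a primitive $\beta$ that is bounded there. Hence, for $s'<s$,
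\[
\mathcal E(s'):=\int_{B_{s'}}|\gamma'|^2=\int_{r=s'}\beta\wedge*\gamma' .
\]
Since $H^2(S^3\times S^3)=0$, in the last integral we may replace $\beta$ by any primitive of the restriction of $\gamma'$ to $\{r=s'\}$. We use the one given by Lemma~\ref{lem:primitive}(1) with $e=\eps/s'$.

If $R_0$ is large and $s_0$ is small, then $g$ is as close as we like to $g_C+\eps^2\theta_C^2$ on $R_0\eps\le r\le s_0$. For the latter metric the integral is at most $\frac{s'}2\|\gamma'_{\mathrm{tan}}\|\|\gamma'_{\mathrm{nor}}\|\le\frac{s'}4\int_{r=s'}|\gamma'|^2$, in terms of the tangential and normal parts of $\gamma'$. So for $g$ we have
\[
\mathcal E(s')\le\frac{s'}3\,\frac{d\mathcal E}{ds'}(s')\qquad(R_0\eps\le s'<s).
\]
Thus $\mathcal E(qs)\le q^3\mathcal E(s)$, and \eqref{eq:decay} follows for small $q$ as before.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Let $\gamma=\Pi\xi$. We show that
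\begin{equation}\label{eq:morrey}
s^{-\mu}\int_{B(p,s)}|\gamma|^2\le C\eps^{7-\mu}[\xi]^2\qquad(p\in M,\ s\ge\eps).
\end{equation}
For $s$ bounded below, this holds because $\|\gamma\|_{L^2}\le\|\xi\|_{L^2}$ and $M$ has bounded diameter. The sets $\{r<s\}$ are comparable with metric balls, so iterating Lemma~\ref{lem:decay}(2) gives \eqref{eq:morrey} when $p$ is a singular point. If $s\ge c_0\operatorname{dist}(p)$, then $B(p,s)$ lies in a ball of comparable radius about a singular point, so \eqref{eq:morrey} holds in this case too. The remaining case follows by iterating Lemma~\ref{lem:decay}(1), starting from the radius $c_0\operatorname{dist}(p)$.

Thus $[\gamma]\le C[\xi]$. In particular, after rescaling by $\eps^{-1}$, the $L^2$ norm of $\gamma$ on any ball of bounded radius is at most $C\|\xi\|$. We have $(d+d^*)\gamma=d^*\xi$. Interior Schauder estimates therefore bound $\gamma$ in $C^{1,\alpha}$ outside $\{t<\eps\}$. At each singular point we take $V$ from Lemma~\ref{lem:vertex}, and we put $\Pi'\xi=\gamma-\Lie_V\varphi$. That lemma bounds the weighted norms of $\Pi'\xi$, and it also gives $[\Lie_V\varphi]\le C\|\xi\|$.
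\end{proof}

\section{Special Lagrangian spheres in partial smoothings}\label{sec:spheres}

Hein and Sun \cite[Appendix A]{HS} showed that the vanishing cycles in a smoothing of a nodal Calabi-Yau $3$-fold have special Lagrangian representatives. We need the same statement when some of the nodes are kept. In this section and the next, $t$ denotes the parameter of a family.

\begin{prop}\label{prop:spheres}
Let $X_t\subset\P^N$, $|t|<1$, be a flat holomorphic family of nodal Calabi-Yau $3$-folds with holomorphically varying volume forms. Near each node $p$ of $X_0$ write the family as $\sum z_i^2=s_p(t)$, and suppose that either $s_p\equiv0$ or $s_p'(0)\ne0$. Then for small $t\ne0$ and each $p$ of the second kind, $X_t$ contains an embedded special Lagrangian $3$-sphere, of some phase, which is isotopic to the vanishing cycle inside the Milnor fibre of $p$.
\end{prop}

\begin{proof}
By versality we may take the coordinates $z$ to extend the charts of Theorem~\ref{thm:HS} on $X_0$. Put $\ell=|t|^{1/3}$, and define $r$ on $X_t$ by the same formula as on $C$.

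\emph{An approximate metric.} Identify $X_t$ with $X_0$ away from the vanishing cycles as follows. Near a smoothed node use $z\mapsto z+s_p\bar z/2|z|^2$. Near the other nodes use the coordinates $z$. Elsewhere use diffeomorphisms depending smoothly on $t$.

The Stenzel metric \cite{Stenzel} on $\{\sum z_i^2=s_p\}$ has a potential $u_p=\frac12r^2+O(\ell^3r^{-1})$. Near a smoothed node we use the potential $u_p+w$, where $w$ is as in Theorem~\ref{thm:HS} and is cut off where $r$ is a large fixed multiple of $\ell$. Near the other nodes we use $\frac12r^2+w$. Elsewhere we use the potential of $\omega_0$ relative to the Fubini-Study form. After subtracting suitable local Fubini-Study potentials from the first two, these agree up to $O(|t|)$ on fixed overlaps. Patching them gives a K\"ahler metric $\omega_t'$ in the polarisation.

Write the Ricci-flat metric as $\omega_t=\omega_t'+i\partial\bar\partial u$, with $u$ bounded and of mean zero, and put $\omega_t^3=e^f(\omega_t')^3$. Near a smoothed node, $\omega_t'$ differs from the Stenzel metric by $O(r^\nu)$. Where $r\gg\ell$, it differs from $\omega_0$ by $O(\ell^3r^{-3})$. The same bounds hold for the holomorphic volume forms. So, up to a normalising constant controlled by the $L^1$ norm of the error, we have $|f|\le C\min(r^\nu,\ell^3r^{-3})$ near such a node and $|f|\le C\ell^3$ elsewhere. For $q>3$ close to $3$ this gives
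\[
\|e^f-1\|_{L^q}\le C\ell^{\frac3{3+\nu}(\nu+\frac6q)}=o(\ell^2).
\]

\emph{The $C^0$ estimate.} The metrics $\omega_t'$ satisfy a uniform Sobolev inequality. This follows from a fixed partition of unity and the scale-invariant Sobolev inequalities on $C$ and on the Stenzel space. They also satisfy a uniform Poincar\'e inequality. Otherwise there would be functions of mean zero and unit $L^2$ norm whose energy tends to zero. The Sobolev inequality prevents concentration, so these would converge to a nonzero constant of mean zero on $X_0^\reg$.

Near the nodes of $X_t$, both $\omega_t$ and $\omega_t'$ are comparable to $|z|^{-2/3}$ times the Euclidean metric. So $|\nabla u|\le C_t/r$ there, and we may integrate by parts. As in Yau's $C^0$ estimate,
\[
\int\big|\nabla|u|^{k/2}\big|^2\le Ck\int|u|^{k-1}|e^f-1|\qquad(k\ge2).
\]
Moser iteration gives $\|u\|_{L^\infty}\le C\|e^f-1\|_{L^q}=o(\ell^2)$.

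\emph{The sphere.} Rescale a neighbourhood of the vanishing cycle to $\{\sum z_i^2=1\}$. The potentials of the rescaled Ricci-flat metrics then converge locally uniformly to the Stenzel potential. Up to constant phases, the holomorphic volume forms also converge. So we can choose convergent local holomorphic coordinates in which all these potentials solve $\det(u_{i\bar j})=1$. By Savin's theorem \cite{Savin}, solutions that converge uniformly to a smooth solution converge smoothly in the interior.

The real sphere is special Lagrangian for the Stenzel metric. Since $H^2(S^3,\R)=0$, it persists, with a nearby phase, under small deformations of the Calabi-Yau structure \cite{McLean}, \cite[Section 8.4]{JoyceBook2}.
\end{proof}

\section{An example and applications to $G_2$ geometry}\label{sec:example}

We now prove Theorem~\ref{thm:main2} and Corollary~\ref{cor:main}. We start from a real nodal $3$-fold containing four planes, and smooth six of its nodes. The six vanishing cycles are the spheres $L_j$, and the planes give the class $c$.

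\begin{ex}\label{ex:main}
Let $Q=\mathrm{Gr}(2,\C^4)\subset\P^5$. A quaternionic structure $\mathsf j$ on $\C^4$ induces a real structure $\sigma$ on $\P^5$, with $Q(\R)=S^4$. For a nonzero vector $v$ and a general hyperplane $U\subset\C^4$, consider the planes
\[
A=\{\text{subspaces containing }v\},\qquad B=\{\text{subspaces contained in }U\}
\]
in $Q$, and their conjugates $\bar A,\bar B$. The planes $A$ and $\bar A$ meet transversally in one point $p_A=\langle v,\mathsf jv\rangle$, which is the only real point of $A$. Likewise $B\cap\bar B=\{p_B\}$, and there are no other intersections. The class $[A]+[B]$ is the square of the hyperplane class. Let $W=A\cup\bar A\cup B\cup\bar B$.

\smallskip\noindent\emph{The nodes:}
The ideal sheaf $\mathcal I_W$ in $Q$ is the product of the ideal sheaves of the four planes, so $\mathcal I_W(4)$ is globally generated. Let $f_0$ be a general section and $X_0=\{f_0=0\}\subset Q$. By Bertini's theorem $X_0$ is smooth away from $W$. At $p_A$ and $p_B$ the quadratic part of $f_0$ is a general bilinear form in the equations of the two planes, so these points are nodes.

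Let $\Lambda$ be one of the planes. Its normal bundle $\mathcal N$ in $Q$ fits into an exact sequence $0\to\mathcal N\to\mathcal O(1)^3\to\mathcal O(2)\to0$, where the last map is given by the coordinates of $\Lambda$. So $c_1(\mathcal N)=c_2(\mathcal N)=1$ and $H^1(\mathcal N)=0$. The singular points of $X_0$ on $\Lambda$ are the zeros of $df_0\in H^0(\Lambda,\mathcal N^*(4))$. These zeros are nondegenerate: at the real point by the above, and elsewhere by global generation. So they are nodes, and there are $c_2(\mathcal N^*(4))=13$ of them. In total $X_0$ has $4\cdot12+2=50$ nodes.

Let $l_i$ and $l_i'$ be linear equations of $A$ and $B$. We choose $f_0$ to be real, general, and close to $(\sum l_i\bar l_i)(\sum l_i'\bar l_i')$. Then $f_0\ge0$ on $S^4$, with nondegenerate zeros at $p_A,p_B$ and no others.

\smallskip\noindent\emph{The partial smoothing:}
Let $\Sigma$ be the set of $13$ nodes on $\Lambda$. The Koszul resolution
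\[
0\to\mathcal O(-3)\to\mathcal N\to\mathcal I_\Sigma(4)\to0
\]
gives $h^1(\mathcal I_\Sigma(4))\le1$. Since $K_\Lambda\otimes\det(\mathcal N^*(4))=\mathcal O(4)$, the residue theorem \cite{GH} gives a linear relation among the values of a quartic on $\Sigma$, with all $13$ coefficients nonzero. Hence any $12$ of these values can be prescribed, and a quartic cannot be nonzero at exactly one point of $\Sigma$.

The ideal of a union of four linear subspaces is $4$-regular \cite{DS}, so every section of $\mathcal O_W(4)$ extends to $\P^5$. Such a section consists of quartics on the four planes that agree at $p_A$ and $p_B$. Choose non-real nodes $q_A\in A$ and $q_B\in B$. Let $\mathcal S$ be the set of $44$ nodes other than
\[
p_A,\ q_A,\ \bar q_A,\ p_B,\ q_B,\ \bar q_B .
\]
It follows that the values of a quartic on $\mathcal S\cup\{p_A,p_B\}$ can be prescribed arbitrarily. Take a real quartic $f_1$ that vanishes on $\mathcal S$ and is negative at $p_A$ and $p_B$. It is then nonzero at $q_A,\bar q_A,q_B,\bar q_B$.

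For $f$ near $f_0$, let $s_p(f)$ be its critical value near the node $p$, in a local trivialisation. The differential of $s_p$ at $f_0$ is evaluation at $p$. So $\{s_p=0:p\in\mathcal S\}$ is a submanifold defined over $\R$, and it contains a curve $f_t=f_0+tf_1+O(t^2)$ defined over $\R$. We put $X=\{f_t=0\}$ for a small $t>0$. This is a real nodal Calabi-Yau $3$-fold with $44$ nodes. Uniqueness of the Ricci-flat metric gives $\sigma^*\omega=-\omega$, and we take $\Omega$ to be a real multiple of the real residue form.

\smallskip\noindent\emph{The smooth locus:}
Let $X'$ be a real smoothing of $X$ in $Q$. It is simply connected, with $b^2=1$ and $b^3=180$. The period of the residue form over the vanishing cycle of $p$ is $s_p$ times a nonvanishing function. The differentials $ds_p$ for $p\in\mathcal S\cup\{p_A,p_B\}$ are independent, so these $46$ vanishing cycles are independent in $H_3(X',\R)$. Now $X^\reg$ is diffeomorphic to the complement in $X'$ of $44$ of them. So it is simply connected, and $H^2(X^\reg,\R)=\R[\omega]$.

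\smallskip\noindent\emph{The spheres:}
By the Morse lemma, $\fix(\sigma)\subset X$ consists of two spheres $L_A,L_B$, which are the vanishing cycles of $p_A,p_B$. We orient them by $\Re\Omega$. Proposition~\ref{prop:spheres} gives special Lagrangian spheres $S_A,S_B$ near $q_A,q_B$. Put
\[
L=L_A\sqcup S_A\sqcup\sigma(S_A)\sqcup L_B\sqcup S_B\sqcup\sigma(S_B).
\]
Then $X^\circ=X^\reg\setminus L$ is homotopy equivalent to $X_0^\reg$, compatibly with $\sigma$. Each plane $\Lambda$ is a divisor in $X_0^\reg$, and so defines a class $c_\Lambda\in H^2(X^\circ,\Z)$. This class restricts to a generator on the ends that come from nodes on $\Lambda$, and to zero on the other ends. Also $\sigma^*c_\Lambda=-c_{\bar\Lambda}$ and $c_\Lambda\cdot[\omega]^2=1$, when $[\omega]$ is the hyperplane class.

Apply the identity \eqref{eq:period} to the class $c_A$ and the form $\Omega$. It shows that $\int_{S_A}\Omega=\pm\int_{L_A}\Omega$ is real, so we can orient $S_A$ to be calibrated by $\Re\Omega$. It then shows that $c_A$ has opposite degrees around $L_A$ and $S_A$. The involution preserves the orientation of $L$ and reverses that of its normal bundle. So the degrees of $c_A+c_{\bar A}$ around $L_A,S_A,\sigma(S_A)$ are $\epsilon_A\cdot(-2,1,1)$ for a sign $\epsilon_A$. The same holds for $B$, with a sign $\epsilon_B$.

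\smallskip\noindent\emph{The class $c$:}
We claim that $\epsilon_B=-\epsilon_A$. The residue form orients both $L_A$ and $L_B$ as boundaries of $\{f_t<0\}$, for one orientation of $S^4$. At $p_A$ and $p_B$ choose real coordinates, compatible with this orientation, in which $f_0=\sum z_i^2$. The planes $A$ and $B$ are then tangent to isotropic planes in $\C^4$. Isotropic planes form two families. These define opposite classes on the link, and have opposite intersection numbers with $\R^4$. The hyperplane class vanishes on $S^4$, so $A\cdot S^4=-B\cdot S^4$. Hence the two tangent planes lie in different families, which proves the claim.

Therefore the class
\[
c=\epsilon_A\,(c_A+c_{\bar A}-c_B-c_{\bar B})
\]
has degree $-2$ around $L_A$ and $L_B$, and degree $1$ around the other four spheres. Each node of $\mathcal S$ lies on exactly one plane, so $c$ restricts to a generator on its link. Finally $c\cdot[\omega]^2=0$. All hypotheses of Theorem~\ref{thm:main1} hold, and we obtain a compact space $M$ with holonomy $G_2$ and $22$ conical singularities.

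\smallskip\noindent\emph{Topology of $M^\reg$:}
The space $P$ is simply connected, because $X^\circ$ is and $c$ is primitive. So $\pi_1(P/\tilde\sigma)=\Z_2$. Its generator lies in the end of the simply connected space $N_{-2}$, and hence $M^\reg$ is simply connected.

We now use real coefficients, and write $H^*(\cdot)^+$ for the $\sigma$-invariant part. The space $X^\circ$ is the complement of $50$ spheres in $X'$, whose classes span a space of dimension at least $46$. So $b^2(X^\circ)\le5$, and $[\omega]$ and the four classes $c_\Lambda$ form a basis of $H^2(X^\circ)$. Thus $\dim H^2(X^\circ)^+=2$. The Thom classes of $L_A$ and $L_B$ are odd under $\sigma$, and the other $48$ spheres are exchanged in pairs. We get an exact sequence
\[
0\to H^2(X^\circ)^+\to\R^{24}\to H^3(X')^+\to H^3(X^\circ)^+\to0 .
\]
Since $\dim H^3(X')^+=90$, this gives $\dim H^3(X^\circ)^+=68$.

By the Gysin sequence, $H^2(P/\tilde\sigma)=H^2(X^\circ)^+$. Also, $H^3(P/\tilde\sigma)$ contains $H^3(X^\circ)^+$, and integration over the circles identifies the quotient with the space of odd classes in $H^2(X^\circ)$ killed by $c$. This space contains $[\omega]$, because $H^4(X^\circ)$ is dual to $H^2_c(X^\circ)=\R[\omega]$.

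To form $M^\reg$ we attach two copies of $S^3\times N_1$ and two of $S^3\times N_{-2}$. Together these have $H^2_c=\R^2$, $H^3_c=0$ and $H^4_c=\R^4$. Hence $b^2(M^\reg)=4$. Moreover $H^3(M^\reg)$ is the kernel of the map $H^3(P/\tilde\sigma)\to\R^4$ given by the periods over the ends of the $N_m$. A class is in this kernel exactly when its integral over the circles has degree zero around every $L_j$, that is, when this integral is a multiple of $[\omega]$. So $b^3(M^\reg)=68+1=69$. This completes the proof of Theorem~\ref{thm:main2}.
\end{ex}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We use the main theorem of \cite{Kar}, whose gauge-fixing hypothesis is verified in \cite{KL}. It concerns a compact $G_2$-space $M$ with conical singularities, together with asymptotically conical $G_2$-manifolds of rate at most $-3$ having the same cones. Their $3$-forms and $4$-forms define cohomology classes on the union of the links. If these classes extend to $M^\reg$, then gluing in the asymptotically conical manifolds at any small scale gives smooth compact $G_2$-manifolds that desingularise $M$.

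At each singular point we take the Bryant-Salamon space $SU(2)^2\times_{SU(2)}\R^4$, formed with the diagonal subgroup that contains our circle action. It has rate $-3$. The condition on $4$-forms is empty, since $H^4(S^3\times S^3)=0$. The class of the $3$-form is pulled back from $SU(2)^2/SU(2)$, and hence from $T$. The $44$ vanishing cycles are independent, so $H^3(X^\circ)^+$ surjects onto the direct sum of the groups $H^3(T)$ over the $22$ pairs of nodes. We saw above that $H^3(X^\circ)^+\subset H^3(M^\reg)$. So the condition on $3$-forms holds.

The smooth manifold is obtained from $M^\reg$ by adding $22$ three-spheres, each of codimension $4$. So it is simply connected, it has $b^2=4$, and its holonomy is $G_2$. Its third cohomology consists of the classes in $H^3(M^\reg)$ with zero period on the linking $3$-spheres. These are unions of circle fibres, and $[\omega]$ vanishes on $T$, so all such periods are zero. Hence $b^3=69$.
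\end{proof}

\end{document}
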